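# The Lusternik–Schnirelmann category of SO(n) is not its cup length

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lusternik–Schnirelmann category of $SO(n)$ equals its mod 2 cup length for $n\le 10$, and equality has been expected for all $n$. We show that it fails in the first open case: $\operatorname{cat}SO(11)\ge 27$, while the cup length is $23$. It also fails for every sufficiently large $n$. Indeed $\operatorname{cat}SO(n)\ge(1-o(1))\,n\log_2 n$, which is asymptotically twice the cup length.

## 1. Introduction

We write $\operatorname{cat}X$ for the least $N$ such that $X$ is covered by $N+1$ open sets, each contractible in $X$. Cohomology has coefficients in $\mathbb F_2$ unless stated otherwise.

The first problem on Ganea's 1971 list [Ga] asks for the category of familiar manifolds, in particular Lie groups. Singhof [Si] proved that $\operatorname{cat}SU(n)=n-1$. Hurder and Töben [HT] end their paper on the transverse category of Riemannian foliations by singling out estimates for $\operatorname{cat}SO(n)$ as a goal of their theory.

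### Previous results

To my knowledge, the best general lower bound has been the mod 2 cup length of $SO(n)$,
$$c(n)=\sum_{k=1}^{n-1}2^{\nu(k)}=\tfrac12 n\log_2 n+O(n),$$
where $\nu$ is the 2-adic valuation. It is sharp in every case computed so far:

| $n$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|---|
| $\operatorname{cat}SO(n)=c(n)$ | 1 | 3 | 4 | 8 | 9 | 11 | 12 | 20 | 21 |

The case $n=5$ is due to James and Singhof [JS], and the cases $6\le n\le 9$ to Iwase, Mimura and Nishimoto [IMN]. Iwase, Kikuchi and Miyauchi [IKM] settled $n=10$ and suggested that $\operatorname{cat}SO(n)=c(n)$ for all $n$. We disprove this.

### New results

For $n\ge3$, let $L$ be the real line bundle associated with the double cover $\mathrm{Spin}(n)\to SO(n)$. Let $\operatorname{ind}(n)$ be the least $N$ such that $(N+1)L=L^{\oplus(N+1)}$ has a nowhere-zero section. Equivalently, it is the least $N$ for which there is a continuous map $f:\mathrm{Spin}(n)\to S^N$ with $f(-g)=-f(g)$.

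The function $\operatorname{ind}(n)$ is nondecreasing. The bundle $L$ is trivial on any open set contractible in $SO(n)$, so a partition of unity gives
$$\operatorname{cat}SO(n)\ge\operatorname{ind}(n).$$

**Theorem A.** *We have $\operatorname{ind}(11)\ge27$. Consequently*
$$\operatorname{cat}SO(11)\ge 27>23=c(11),\qquad \operatorname{cat}SO(12)\ge27>24=c(12).$$

**Theorem B.** *We have*
$$\operatorname{cat}SO(n)\ge\operatorname{ind}(n)\ge n\log_2n-O(n\log\log n).$$
*In particular $\liminf_{n\to\infty}\operatorname{cat}SO(n)/c(n)\ge2$. Moreover, $\operatorname{cat}SO(n)>c(n)$ for every $n\ge2^{28}$.*

Thus $n=11$ is the smallest counterexample, and the cup length is not even asymptotically correct. The double cover alone forces both conclusions, although $w_1(L)^{2n}=0$. We do not determine the exact category, and we do not settle the whole range $13\le n<2^{28}$.

### Methods and credit

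Theorem A uses a secondary cohomology operation. Its addition formula is of the kind studied by Brown and Peterson. Proposition 2.2 is an analogue, for a sphere bundle over $SO(11)$, of formulas for $H^*(\mathrm{Spin}(n))$ in [IKT].

For Theorem B we restrict $L$ to a product of about $\log_2n$ projective spaces. Euler classes in complex-oriented cohomology were used on products of two projective spaces by Astey and by Davis [D1], and on longer products by Davis [D2]. We evaluate such a class in Drinfeld's ring of level structures, whose use in topology goes back to Hopkins–Kuhn–Ravenel, Ando and Strickland.

The two proofs are independent.

## 2. A secondary operation

Write $\operatorname{Sq}=\sum_i\operatorname{Sq}^i$. We use the following standard fact twice.

**(C)** Suppose that a connected Hopf algebra over $\mathbb F_2$ has as a basis the square-free monomials in primitive elements $p_1,\dots,p_k$. It is then an exterior coalgebra, so its cobar cohomology is the polynomial ring on the $p_i$. Hence every normalized 2-cocycle is cohomologous to a linear combination of tensors $p_i\otimes p_j$. One tensor suffices for each unordered pair $\{i,j\}$, with $i=j$ allowed, and it may be taken in either order.

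### 2.1. Definition

Let $W$ be the homotopy fibre of
$$\operatorname{Sq}^8\operatorname{Sq}^4\operatorname{Sq}^2:K(\mathbb F_2,2)\to K(\mathbb F_2,16).$$
This is an infinite loop space. For finite complexes $X$ there is a natural exact sequence of abelian groups
$$0\to H^{15}(X)\to[X,W]\to H^2(X)\xrightarrow{\ a\mapsto a^8\ }H^{16}(X).$$
Injectivity on the left holds because $\operatorname{Sq}^2$ vanishes on $H^1$.

Let $\lambda$ be a complex line bundle on $X$ whose mod 2 Chern class satisfies $\bar c(\lambda)^8=0$. A *lift* of $\lambda$ is an element $\ell\in[X,W]$ mapping to $\bar c(\lambda)$. The bundle $\mathcal O(1)$ on $\mathbb{CP}^7$ has a unique lift $\ell_0$.

Let $\pi:S\to X$ be the sphere bundle of $8\lambda$. A nonzero vector in $\lambda_x\otimes\mathbb C^8$ determines a line in $\mathbb C^8$. This defines a map $\rho:S\to\mathbb{CP}^7$ that is the Hopf map on each fibre and satisfies $\rho^*\mathcal O(1)\cong\pi^*\lambda$. Given a lift $\ell$, put
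$$z=\pi^*\ell-\rho^*\ell_0\in H^{15}(S).$$

The class $z$ is nonzero on each fibre. Otherwise $\ell_0$ would extend over $\mathbb{CP}^8$, where the generator of $H^2$ has nonzero eighth power. Hence $H^*(S)$ is free over $H^*(X)$ on $1$ and $z$.

The coboundary map of the disc–sphere pair has kernel $H^*(X)$ and sends $z$ to the Thom class $U$. Since $\operatorname{Sq}U=(1+\bar c(\lambda))^8U=U$, we obtain a class
$$\Phi(\lambda,\ell):=\operatorname{Sq}z+z\in H^{\ge16}(X).$$
It is natural under pullback, and
$$\Phi(\lambda,\ell+v)=\Phi(\lambda,\ell)+\operatorname{Sq}v+v\qquad(v\in H^{15}(X)).\tag{1}$$

**Lemma 2.1.** $\ \Phi(\lambda\otimes\lambda',\ell+\ell')=\Phi(\lambda,\ell)+\Phi(\lambda',\ell')+\bar c(\lambda)^4\bar c(\lambda')^4$.

*Proof.* Let $\Psi(a,b)\in\mathbb F_2[a,b]/(a^8,b^8)$ be the value of $\Phi$ for $\mathcal O(1,1)$ on $Y=\mathbb{CP}^7\times\mathbb{CP}^7$, with its unique lift.

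Pull back from $X$ to the fibre product of the sphere bundles of $8\lambda$ and $8\lambda'$. This is injective on cohomology. There $\ell=\rho^*\ell_0+z$ and $\ell'=\rho'^*\ell_0+z'$, so (1) gives
$$\Phi(\lambda\otimes\lambda',\ell+\ell')=\Phi(\lambda,\ell)+\Phi(\lambda',\ell')+\Psi(\bar c(\lambda),\bar c(\lambda')).$$
Applying this in two ways on $(\mathbb{CP}^7)^3$ gives
$$\Psi(a,b)+\Psi(a+b,c)=\Psi(b,c)+\Psi(a,b+c).$$
Thus $\Psi$ is a 2-cocycle for the Hopf algebra $\mathbb F_2[a]/(a^8)$. All its terms have polynomial degree at least 8, and there are no nonzero coboundaries in those degrees. By (C), with primitives $a,a^2,a^4$, either $\Psi=a^4b^4$ or $\Psi=0$.

Now let $S$ be the sphere bundle of $8\mathcal O(1,1)$. Its integral Euler class is $(a+b)^8\in\mathbb Z[a,b]/(a^8,b^8)$. The nonzero coefficients take the values $8,28,56,70$, with greatest common divisor 2. By the Gysin sequence, $H^{15}(S;\mathbb Z)=0$ and the torsion subgroup of $H^{16}(S;\mathbb Z)$ is $\mathbb Z/2$.

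The integral Bockstein of $z$ must therefore generate this torsion subgroup. Its reduction $\operatorname{Sq}^1z$ is nonzero, so $\Psi\neq0$. ∎

### 2.2. Evaluation on SO(11)

Put $G=SO(11)$. By Borel [Bo], $H^*(G)$ has as a basis the square-free monomials in primitive classes $x_1,\dots,x_{10}$, with $\deg x_k=k$ and
$$\operatorname{Sq}^ix_k=\binom ki x_{k+i},\qquad x_k=0\ \text{ for }k>10.$$
In particular $x_k^2=x_{2k}$. Put $t=x_1=w_1(L)$, so that $t^{16}=0$.

**Proposition 2.2.** *The sphere bundle $S$ of $16L$ over $G$ has a class $z\in H^{15}(S)$, nonzero on the fibres, such that $\operatorname{Sq}z=z+x_9x_{10}$.*

*Proof.* Take $\lambda=L\otimes\mathbb C$, so that $8\lambda=16L$ and $\bar c(\lambda)^4=x_8$. Choose a lift $\ell$. Let $\mu,p_1,p_2:G\times G\to G$ be the multiplication and the projections. Then
$$\delta=\mu^*\ell-p_1^*\ell-p_2^*\ell\in H^{15}(G\times G)$$
is a normalized 2-cocycle. Replacing $\ell$ by $\ell+v$ changes $\delta$ by the coboundary of $v$. By (C), we may assume that
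$$\delta=\varepsilon_1\,x_5\otimes x_{10}+\varepsilon_2\,x_6\otimes x_9+\varepsilon_3\,x_8\otimes x_7 .$$

Since $\mu^*\lambda\cong p_1^*\lambda\otimes p_2^*\lambda$, Lemma 2.1 and (1) give the reduced coproduct of $\Phi=\Phi(\lambda,\ell)$:
$$\bar\mu^*\Phi=x_8\otimes x_8+\operatorname{Sq}\delta+\delta.\tag{2}$$
The components of the right side in degrees 16 and 17 are
$$(1+\varepsilon_3)\,x_8\otimes x_8+(\varepsilon_1+\varepsilon_2)\,x_6\otimes x_{10}
\qquad\text{and}\qquad(\varepsilon_2+\varepsilon_3)\,x_8\otimes x_9 .$$
Every reduced coproduct in $H^*(G)$ is symmetric and has no term $x_8\otimes x_8$. Hence $\varepsilon_1=\varepsilon_2=\varepsilon_3=1$. Then
$$\begin{aligned}\operatorname{Sq}\delta={}&(x_5+x_6+x_9+x_{10})\otimes x_{10}+(x_6+x_8+x_{10})\otimes(x_9+x_{10})\\&+x_8\otimes(x_7+x_8+x_9+x_{10}),\end{aligned}$$
and (2) becomes $\bar\mu^*\Phi=x_9\otimes x_{10}+x_{10}\otimes x_9$.

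So $\Phi+x_9x_{10}$ is primitive. There are no nonzero primitives in degrees above 10, so $\Phi=x_9x_{10}$. ∎

**Corollary 2.3.** *If $27L$ has a nowhere-zero section over $G$, then some $u\in H^{26}(G)$ satisfies*
$$(1+t)^5\operatorname{Sq}u+u=t^{11}x_9x_{10}.\tag{3}$$

*Proof.* Let $\sigma$ be a section of the sphere bundle $S'$ of $27L$, and let $U'$ be the Thom class. The coboundary maps $\ker\sigma^*\subset H^*(S')$ isomorphically onto $H^*(G)U'$. This isomorphism respects Steenrod squares and multiplication by $H^*(G)$. The preimage $z'$ of $U'$ therefore satisfies
$$\operatorname{Sq}z'=(1+t)^{27}z'=(1+t)^{11}z'.$$

Under $16L\subset27L$, the class $U'$ restricts to $t^{11}U$. Hence $z'|_S=t^{11}z+u$ for some $u\in H^{26}(G)$. Proposition 2.2 gives
$$t^{11}(1+t)^{11}(z+x_9x_{10})+\operatorname{Sq}u=(1+t)^{11}(t^{11}z+u).$$
Multiply by $(1+t)^5$ and use $(1+t)^{16}=1$. ∎

## 3. Proof of Theorem A

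We show that the linear equation (3) has no solution.

**A basis.** Write $T$ for the index 10. For $k\in\{3,5,6,7,9,T\}$ put $y_k=x_k+t^k$. For a set $A$ of such indices, let $y_A=\prod_{k\in A}y_k$, and let $|A|$ be the *sum* of the elements of $A$. The $y_A$ form a basis of $H^*(G)$ over $\mathbb F_2[t]/(t^{16})$. We have
$$\begin{aligned}
\operatorname{Sq}y_3&=y_3+y_5+y_6, &\operatorname{Sq}y_7&=y_7+y_9+y_T+t^{11}+t^{12}+t^{13}+t^{14},\\
\operatorname{Sq}y_5&=y_5+y_6+y_9+y_T, &\operatorname{Sq}y_9&=y_9+y_T,\\
\operatorname{Sq}y_6&=y_6+y_T+t^{12}, &\operatorname{Sq}y_T&=y_T+t^{12}.
\end{aligned}$$
Also $y_5^2=y_T$, $y_6^2=t^{12}$ and $y_9^2=y_T^2=0$.

By the Cartan formula, $\operatorname{Sq}y_A$ is congruent modulo $t^{11}$ to a sum of distinct monomials $y_B$. Write $A\to B$ if $y_B$ occurs in this sum. Always $A\to A$. The following table lists all other arrows for $11\le|A|\le26$.

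| degree of $A$ | arrows |
|---|---|
| 11 | **56** → 5T, 69, 9T |
| 12 | **39** → 3T, 59, 5T, 69, 6T; **57** → 67, 59, 5T, 69, 6T, 79, 7T |
| 13 | **3T** → 5T, 6T; **67** → 69, 6T, 7T, 9T |
| 14 | **59** → 5T, 69, 6T; **356** → 6T, 35T, 369, 569, 56T, 39T, 59T, 69T |
| 15 | **5T** → 6T, 9T; **69** → 6T, 9T; **357** → 7T, 9T, 367, 359, 35T, 369, 36T, 379, 37T, 579, 57T, 679, 67T |
| 16 | **6T** none; **79** → 7T; **367** → 369, 567, 36T, 37T, 569, 56T, 39T, 57T, 67T, 59T, 69T |
| 17 | **7T** → 9T; **359** → 9T, 35T, 369, 36T |
| 18 | **35T** → 36T, 39T, 59T, 69T; **369** → 36T, 569, 56T, 39T, 59T, 69T; **567** → 569, 56T, 57T, 679, 59T, 69T, 79T |
| 19 | **9T** none; **36T** → 56T; **379** → 37T, 579, 57T, 679, 67T |
| 20 | **37T** → 39T, 57T, 67T, 59T, 69T; **569** → 56T, 59T, 69T |
| 21 | **56T** → 69T; **579** → 57T, 679, 67T; **3567** → 67T, 69T, 3569, 356T, 357T, 3679, 359T, 369T, 379T, 5679, 567T, 579T, 679T |
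| 22 | **39T** → 59T, 69T; **57T** → 67T, 59T, 69T, 79T; **679** → 67T, 79T |
| 23 | **67T** → 69T; **3569** → 69T, 356T, 359T, 369T |
| 24 | **59T** → 69T; **356T** → 369T, 569T; **3579** → 79T, 357T, 3679, 367T |
| 25 | **69T** none; **357T** → 367T, 359T, 369T, 379T, 579T, 679T; **3679** → 367T, 379T, 5679, 567T, 579T, 679T |
| 26 | **79T** none; **367T** → 369T, 567T, 569T |

**The equations.** Suppose that
$$u=\sum_{11\le|A|\le26}u_A\,t^{26-|A|}y_A,\qquad u_A\in\mathbb F_2,$$
solves (3). Since $t^{11}x_9x_{10}=t^{11}y_{9T}$, this means that
$$\sum_A u_A\,t^{26-|A|}(1+t)^{31-|A|}\operatorname{Sq}y_A=u+t^{11}y_{9T}.\tag{4}$$

Let $(i,B)$ denote the equation obtained by comparing coefficients of $t^iy_B$ in (4). We only use pairs with $i+|B|>26$, so the term $u$ on the right does not contribute.

Call a degree $d\le 26$ *admissible for $i$* if $\binom{31-d}{i+d-26}$ is odd. By Lucas's theorem, this means that $i+d-26$ is nonnegative and shares no binary digit 1 with $d$. Apart from the multiples of $t^{11}$ omitted from the table, the left side of $(i,B)$ is the sum of those $u_A$ with $A\to B$ and $|A|$ admissible for $i$.

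**Step 1.** The omitted terms do not affect equations with $i<11$. We obtain:

| $(i,B)$ | admissible degrees | equation |
|---|---|---|
| (0, 567T) | 26 | $u_{367T}=0$ |
| (1, 79T) | 25, 26 | $u_{79T}=0$ |
| (1, 5679) | 25, 26 | $u_{3679}=0$ |
| (1, 359T) | 25, 26 | $u_{357T}=0$ |
| (2, 79T) | 24 | $u_{3579}=0$ |
| (2, 369T) | 24 | $u_{356T}=0$ |
| (2, 69T) | 24 | $u_{59T}=0$ |
| (3, 356T) | 23, 24, 25 | $u_{3569}+u_{356T}=0$ |
| (3, 69T) | 23, 24, 25 | $u_{67T}+u_{3569}+u_{59T}+u_{69T}=0$ |
| (4, 59T) | 22, 24, 26 | $u_{39T}+u_{57T}+u_{59T}=0$ |
| (4, 67T) | 22, 24, 26 | $u_{57T}+u_{679}=0$ |
| (5, 39T) | 21, 22, 24, 25, 26 | $u_{39T}=0$ |

Thus $u_{67T}=u_{69T}$, and every other $u_A$ with $|A|\ge22$ vanishes.

**Step 2.** We account for the omitted terms. If $|A|\le21$, the factor $t^{26-|A|}$ kills them. For $A=67T$ and $A=69T$, their contributions to the left side of (4) are respectively
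$$u_{67T}\bigl(t^{14}y_{6T}+t^{15}y_{67}+t^{15}y_{69}\bigr),\qquad u_{69T}\,(t^{13}+t^{15})(y_{69}+y_{6T}).$$
By Step 1, the total omitted contribution is
$$u_{69T}\bigl(t^{13}y_{69}+(t^{13}+t^{14}+t^{15})y_{6T}+t^{15}y_{67}\bigr).$$
This affects none of the following equations:

| $(i,B)$ | admissible degrees | equation |
|---|---|---|
| (6, 56T) | 20, 24 | $u_{569}=0$ |
| (8, 679) | 18, 20, 24 | $u_{567}=0$ |
| (8, 569) | 18, 20, 24 | $u_{369}+u_{567}+u_{569}=0$ |
| (11, 367) | 15, 16, 17, 19, 23 | $u_{357}+u_{367}=0$ |
| (11, 6T) | 15, 16, 17, 19, 23 | $u_{5T}+u_{69}+u_{6T}=0$ |
| (11, 9T) | 15, 16, 17, 19, 23 | $u_{5T}+u_{69}+u_{357}+u_{7T}+u_{359}+u_{9T}=1$ |
| (12, 69) | 14, 16, 18, 22 | $u_{59}=0$ |
| (12, 6T) | 14, 16, 18, 22 | $u_{59}+u_{356}+u_{6T}=0$ |
| (12, 369) | 14, 16, 18, 22 | $u_{356}+u_{367}+u_{369}=0$ |
| (14, 69) | 12, 16, 20 | $u_{39}+u_{57}=0$ |
| (15, 69) | 11, 12, 13, 16, 17, 19, 20, 21 | $u_{56}+u_{39}+u_{57}+u_{67}=0$ |
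| (15, 9T) | 11, 12, 13, 16, 17, 19, 20, 21 | $u_{56}+u_{67}+u_{7T}+u_{359}+u_{9T}=0$ |

Every unknown in these twelve equations occurs exactly twice. Their sum is therefore $0=1$.

Hence (3) has no solution. By Corollary 2.3, $27L$ has no nowhere-zero section over $SO(11)$. So $\operatorname{ind}(12)\ge\operatorname{ind}(11)\ge27$. ∎

## 4. Products of projective spaces

Let $\alpha(m)$ be the number of ones in the binary expansion of $m$.

**Proposition 4.1.** *Let $h\ge2$ and $m\ge1$, and put $s=h\alpha(m)-\alpha(hm)$. Let $R$ be a power of 2 with*
$$R\ge2^h\qquad\text{and}\qquad R>2^{h-1}s.$$
*Put $M=R(m+1)$ and $N=hRm$. Let $\zeta$ be the tensor product of the $h$ tautological real line bundles on $P=(\mathbb{RP}^{2M-1})^h$. Then $2N\zeta$ has no nowhere-zero section.*

We use two published results. Let $k=\overline{\mathbb F}_2$.

**Morava $E$-theory** (Goerss–Hopkins–Miller [GH]). There is an even periodic $E_\infty$ ring spectrum $E$ with
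$$E_0=\mathbb W(k)[[u_1,\dots,u_{h-1}]],$$
where $\mathbb W(k)$ is the ring of Witt vectors. Its formal group law $F$ is the universal deformation of a formal group law of height $h$ over $k$. We place Euler classes of complex bundles in degree 0.

**Level structures** (Drinfeld [Dr, Proposition 4.3]). The $E_0$-algebra $D$ classifying full level-2 structures on $F$ is a complete regular local ring of dimension $h$ with residue field $k$. The coordinates $\xi_1,\dots,\xi_h$ of the universal basis generate its maximal ideal $\mathfrak m$. For $I\subset\{1,\dots,h\}$, let $\xi_I$ be the $F$-sum of the $\xi_i$ with $i\in I$. Then
$$[2]_F(X)=(\text{unit})\cdot\prod_I(X-\xi_I)\quad\text{in }D[[X]].\tag{5}$$

Put $y=\xi_1+_F\cdots+_F\xi_h$ and $J=(\xi_1^M,\dots,\xi_h^M)\subset D$. Proposition 4.1 follows from the next two lemmas.

**Lemma 4.2.** *If $2N\zeta$ has a nowhere-zero section, then $y^N\in J$.*

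*Proof.* Let $Y=(\mathbb{CP}^{M-1})^h$. Let $X_i$ be the Euler class of the $i$-th tautological bundle $\eta_i$, so that
$$E^0(Y)=E_0[[X_1,\dots,X_h]]/(X_1^M,\dots,X_h^M).$$

The map $E_0[[X_1,\dots,X_h]]\to D$, $X_i\mapsto\xi_i$, is a surjection of regular local rings of dimensions $2h$ and $h$. Its kernel is therefore generated by $h$ elements $g_1,\dots,g_h$. By (5), the kernel contains each $[2]_F(X_i)$.

The $g_i$ and the $X_i^M$ together form a system of parameters, hence a regular sequence in any order. So the $g_i$ form a regular sequence in $E^0(Y)$, in any order, with quotient $D/J$.

Write $E^Z$ for the function spectrum from $Z_+$ to $E$. In modules over the commutative ring spectrum $E^Y$, let $Q_i$ be the cofibre of multiplication by $g_i$ on $E^Y$. Put
$$Q=Q_1\wedge_{E^Y}\cdots\wedge_{E^Y}Q_h.$$
By regularity, $\pi_0Q=D/J$ and $\pi_1Q_i=0$.

Multiplication by $g_i$ on $Q_i$ is null after precomposition with $E^Y\to Q_i$. It thus factors through a module map $\Sigma E^Y\to Q_i$, which is null because $\pi_1Q_i=0$. It follows that every element of $(g_1,\dots,g_h)$ acts on $Q$ by a null map.

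For a space $Z$ over $Y$, put $\mathcal T(Z)=\pi_0(E^Z\wedge_{E^Y}Q)$. Let $Z'\to Z$ be the circle bundle of the pullback of $\eta_i^{\otimes2}$. The Thom isomorphism gives the Gysin cofibre sequence of $E^Y$-modules
$$E^Z\xrightarrow{\ [2]_F(X_i)\ }E^Z\longrightarrow E^{Z'}.$$
Its first map becomes null after smashing with $Q$. Hence $\mathcal T(Z)\to\mathcal T(Z')$ is injective.

The projection $P\to Y$ is a composite of $h$ such circle bundles. So $D/J=\mathcal T(Y)\to\mathcal T(P)$ is injective.

Finally, $2N\zeta$ is the real bundle underlying the pullback of $N(\eta_1\otimes\cdots\otimes\eta_h)$. A nowhere-zero section forces its Euler class $(X_1+_F\cdots+_FX_h)^N$ to vanish in $E^0(P)$, and hence in $\mathcal T(P)$. By injectivity, $y^N=0$ in $D/J$. ∎

**Lemma 4.3.** $y^N\notin J$.

*Proof.* The associated graded ring of $D$ for the $\mathfrak m$-adic filtration is $k[\xi_1,\dots,\xi_h]$. Put $q=2^h-1$. Comparing coefficients of $X$ in (5) shows that $2\in\mathfrak m^q$. It also shows that the initial form of $2$ is a nonzero scalar multiple of
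$$\Delta=\prod_{I\ne\emptyset}\ \sum_{i\in I}\xi_i .$$

Write $y=\xi_1+\cdots+\xi_h+w$ with $w\in\mathfrak m^2$. Modulo $J$,
$$y^N\equiv\sum_{\substack{j+a_1+\cdots+a_h=N\\ a_1,\dots,a_h<M}}\frac{N!}{j!\,a_1!\cdots a_h!}\;w^j\xi_1^{a_1}\cdots\xi_h^{a_h}.\tag{6}$$
We show that exactly one term of this sum has least $\mathfrak m$-adic order.

For a given term, write
$$a_i=R(m-d_i)+b_i,\qquad j=Rj'+b_0,$$
with $0\le d_i\le m$ and $0\le b_0,\dots,b_h<R$. Since $N=hRm$, there is an integer $p\ge0$ with
$$\sum_{i=0}^hb_i=Rp,\qquad\sum_{i=1}^hd_i=p+j'.$$

Every power of 2 in the binary expansion of a $b_i$ is at most $R/2$, so $\sum_{i=0}^h\alpha(b_i)\ge2p$. Subadditivity of $\alpha$ gives $\alpha(m-d_i)\ge\alpha(m)-d_i$. By Legendre's formula, the 2-adic valuation of the multinomial coefficient is
$$v=\alpha(j)+\sum_{i=1}^h\alpha(a_i)-\alpha(N)\ \ge\ h\alpha(m)-(p+j')+2p-\alpha(hm)=s+p-j'.$$

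The term therefore has $\mathfrak m$-adic order at least
$$qv+N+j\ \ge\ N+qs+qp+(j-qj').$$
Since $R>q$, this exceeds $N+qs$ unless $p=j=0$. If $p=j=0$, then every $a_i$ equals $Rm$ and $v=s$. Thus (6) gives
$$y^N\equiv(\text{unit})\cdot2^s(\xi_1\cdots\xi_h)^{Rm}\pmod{J+\mathfrak m^{N+qs+1}}.$$

If $y^N\in J$, it follows that $\Delta^s(\xi_1\cdots\xi_h)^{Rm}$ lies in the ideal of initial forms of $J$. That ideal is $(\xi_1^M,\dots,\xi_h^M)$, because these elements form a regular sequence in the graded ring. But the lexicographically leading monomial of $\Delta^s(\xi_1\cdots\xi_h)^{Rm}$ is
$$\prod_{i=1}^h\xi_i^{\,Rm+2^{h-i}s}.$$
All its exponents are less than $Rm+R=M$, a contradiction. ∎

## 5. Proof of Theorem B

**Proposition 5.1.** *Let $r=\lfloor\log_2n\rfloor$. If integers $h\ge2$ and $b\ge1$ satisfy $hb\le2^{r-b-h}$, then*
$$\operatorname{ind}(n)>(1-2^{1-b})\,hn.$$

*Proof.* Put $R=2^{r-1-b}$ and $m=\lfloor n/(2R)\rfloor-1$. Then $2^b-1\le m\le2^{b+1}-2$. Hence $\alpha(m)\le b$, and so $s=h\alpha(m)-\alpha(hm)<hb$.

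By hypothesis $R\ge2^{h-1}hb$. Both conditions of Proposition 4.1 therefore hold. Also $2M=2R(m+1)\le n$.

Let $\tau_v$ be the reflection of $\mathbb R^n$ in the hyperplane $v^\perp$. The map
$$\mathbb{RP}^{2M-1}\to SO(n),\qquad[v]\mapsto\tau_v\tau_{e_1},$$
sends a projective line through $[e_1]$ to a full loop of plane rotations. So it pulls $L$ back to the tautological bundle. Since $w_1(L)$ is primitive, the product of $h$ such maps is a map $P\to SO(n)$ that pulls $L$ back to $\zeta$.

By Proposition 4.1, $2NL$ has no nowhere-zero section. Therefore
$$\operatorname{ind}(n)\ge2hRm>h(n-4R)\ge(1-2^{1-b})\,hn.\qquad∎$$

**The asymptotic bound.** For large $n$, take
$$b=\lceil\log_2r\rceil,\qquad h=r-b-\lceil\log_2(rb)\rceil.$$
Then $hb\le rb\le2^{r-b-h}$ and $2^{1-b}h\le2$. Proposition 5.1 gives
$$\operatorname{ind}(n)>(h-2)\,n=n\log_2n-O(n\log\log n).$$

**Comparison with the cup length.** From $2^{\nu(k)}=1+\sum_{j=1}^{\nu(k)}2^{j-1}$ we get
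$$c(n)=n-1+\sum_{j=1}^r2^{j-1}\Bigl\lfloor\frac{n-1}{2^j}\Bigr\rfloor<\frac{(r+2)\,n}2.$$
Together with the asymptotic bound, this proves the statement about the lower limit.

Now let $r\ge28$. Take $b=5$ and $h=\lceil8(r+2)/15\rceil$. For $r=28,29,30$ we have $h=16,17,18$, and in each case $5h\le128=2^{r-5-h}$.

Increasing $r$ by 3 increases $h$ by at most 2. This at least doubles $2^{r-5-h}$ and less than doubles $5h$. So $5h\le2^{r-5-h}$ for all $r\ge28$, and Proposition 5.1 gives
$$\operatorname{cat}SO(n)\ge\operatorname{ind}(n)>\tfrac{15}{16}\,hn\ge\frac{(r+2)\,n}{2}>c(n).\qquad∎$$

## 6. Consequences

**Critical points and motion planning.** By the Lusternik–Schnirelmann theorem, every $C^1$ function on $SO(11)$ has at least 28 critical points. Every $C^1$ function on $SO(n)$ has at least $(1-o(1))\,n\log_2n$. The normalized topological complexity of a connected Lie group equals its category [Fa], so Theorems A and B also apply to $\mathrm{TC}(SO(n))$.

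**The conjugation action.** Hurder and Töben propose to study $\operatorname{cat}SO(n)$ through the conjugation action. For $SU(n)$, the equivariant category of this action equals the ordinary category. For $SO(n)$, Theorem B shows that the two have different orders of growth, by the following elementary calculation.

Let $n\ge3$ and $l=\lfloor n/2\rfloor$. We claim that the least number of invariant open sets that cover $SO(n)$ and deform equivariantly into single conjugacy classes is $l+1$.

Order the rotation angles of an element as
$$\pi=\theta_0\ge\theta_1\ge\cdots\ge\theta_l\ge\theta_{l+1}=0.$$
The invariant open sets $\{\theta_j>\theta_{j+1}\}$, for $0\le j\le l$, cover $SO(n)$. On the $j$-th set, move the first $j$ angles linearly to $\pi$ and the others linearly to $0$. This is an equivariant deformation onto the class of $\gamma_j=\operatorname{diag}(-I_{2j},I_{n-2j})$.

Conversely, each $\gamma_j$ is fixed by the group of diagonal matrices in $SO(n)$, and the fixed set of this group is finite. So an equivariant deformation cannot move $\gamma_j$. The $\gamma_j$ are pairwise non-conjugate, so they lie in different sets of any such cover. This proves the claim.

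## References

- [Bo] A. Borel, *Sur l'homologie et la cohomologie des groupes de Lie compacts connexes*, Amer. J. Math. 76 (1954), 273–342.
- [D1] D. M. Davis, *A strong non-immersion theorem for real projective spaces*, Ann. of Math. 120 (1984), 517–528.
- [D2] D. M. Davis, *Bounds for higher topological complexity of real projective space implied by BP*, arXiv:1801.06006.
- [Dr] V. G. Drinfeld, *Elliptic modules*, Math. USSR-Sb. 23 (1974), 561–592.
- [Fa] M. Farber, *Instabilities of robot motion*, Topology Appl. 140 (2004), 245–266.
- [Ga] T. Ganea, *Some problems on numerical homotopy invariants*, Lecture Notes in Math. 249 (1971), 23–30.
- [GH] P. G. Goerss and M. J. Hopkins, *Moduli spaces of commutative ring spectra*, in Structured Ring Spectra, London Math. Soc. Lecture Note Ser. 315 (2004), 151–200.
- [HT] S. Hurder and D. Töben, *Transverse LS-category for Riemannian foliations*, arXiv preprint, April 2007.
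- [IKM] N. Iwase, K. Kikuchi and T. Miyauchi, *On Lusternik–Schnirelmann category of SO(10)*, Fund. Math. 234 (2016), 201–227; arXiv:0712.3637.
- [IKT] K. Ishitoya, A. Kono and H. Toda, *Hopf algebra structure of mod 2 cohomology of simple Lie groups*, Publ. RIMS 12 (1976), 141–167.
- [IMN] N. Iwase, M. Mimura and T. Nishimoto, *Lusternik–Schnirelmann category of non-simply connected compact simple Lie groups*, Topology Appl. 150 (2005), 111–123; arXiv:math/0303085.
- [JS] I. M. James and W. Singhof, *On the category of fibre bundles, Lie groups, and Frobenius maps*, Contemp. Math. 227 (1999), 177–189.
- [Si] W. Singhof, *On the Lusternik–Schnirelmann category of Lie groups*, Math. Z. 145 (1975), 111–116.
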